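# Quartic fields counted by their ramified primes, and octahedral modular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is conjectured that there are $O(X^{1+\varepsilon})$ quartic fields whose ramified primes have product at most $X$. We prove the bound $O(X^{4/3+\varepsilon})$; earlier results give the exponent $1.557$. The same bound follows for tetrahedral and octahedral Artin representations of conductor at most $X$, with arbitrary determinant. The conjecture itself remains open. The main step is an estimate for the $2$-torsion in the class groups of cubic fields, summed over the fields with a given product of ramified primes or less.

## 1. Introduction

In [DH] Davenport and Heilbronn counted cubic fields by discriminant, and in [B2] Bhargava did the same for quartic fields. Malle [M] predicted the outcome for every Galois group, and Ellenberg–Venkatesh [EV] extended the prediction to other ways of weighting ramification. The simplest weight is the product $r(L)$ of the primes that ramify in $L$, put forward by Wood [W1] and Bartel–Lenstra [BL]. Cubic fields were counted in this ordering by Shankar–Thorne [ST]. For quartic fields, even the exponent of growth is unknown.

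### 1.1. The conjecture

Let $N_4(X)$ be the number of isomorphism classes of quartic fields $L$ with $r(L)\le X$.

**Conjecture 1.1.** For every $\varepsilon>0$ we have $N_4(X)\ll_\varepsilon X^{1+\varepsilon}$.

*Remark 1.2.* The problem reduces to bounding $h_2(K)=\#\mathrm{Cl}(K)[2]$ on average over cubic fields $K$ with $r(K)\le X$. There are $X^{1+o(1)}$ such fields, but their discriminants $\Delta_K$ range up to about $X^2$. Thus [B2] gives only the exponent $2$. The best earlier bound we know comes from the estimate $h_2(K)\ll|\Delta_K|^{0.2785}$ of Bhargava–Shankar–Taniguchi–Thorne–Tsimerman–Zhao [B+], which yields $N_4(X)\ll X^{1.557+\varepsilon}$.

*Remark 1.3.* Quartic fields with group $A_4$ or $S_4$ correspond to tetrahedral or octahedral projective Galois representations. One expects $O(q^\varepsilon)$ weight one newforms of these types with given level $q$ and character. After the work of Duke [D], Michel–Venkatesh [MV] obtained $O(q^{2/3+\varepsilon})$ and $O(q^{4/5+\varepsilon})$ respectively; see also [E, K]. Bhargava–Ghate [BG] showed that the number of octahedral forms is bounded on average over prime levels.

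### 1.2. Main results

We do not prove Conjecture 1.1. Our result towards it is the following.

**Theorem 1.4.** *We have $N_4(X)\ll_\varepsilon X^{4/3+\varepsilon}$.*

**Theorem 1.5.** *Up to isomorphism, there are $O_\varepsilon(X^{4/3+\varepsilon})$ continuous representations $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)\to\mathrm{GL}_2(\mathbb C)$ of conductor at most $X$ with projective image $A_4$ or $S_4$.*

By Deligne–Serre [DS], this also bounds the number of tetrahedral and octahedral newforms of weight one and level at most $X$, all characters taken together. Both theorems are deduced from one statement on class groups.

**Theorem 1.6.** *As $K$ runs over cubic fields,*
$$\sum_{r(K)\le X}h_2(K)\ll_\varepsilon X^{4/3+\varepsilon}.$$

This is what the unproved pointwise bound $h_2(K)\ll|\Delta_K|^{1/6+\varepsilon}$ would give.

### 1.3. Square resultants

Represent $K$ by a reduced binary cubic form $F$ of size $T=|\Delta_K|^{1/4}$. As in [B+], a $2$-torsion class gives a small element of square norm. We write this element as a binary quadratic form $G$ of size $T^{2/3}$, so that
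$$\mathrm{Res}(F,G)=\pm\,\square .$$
This relation is also visible in Bhargava's parametrization [B1] by symmetric matrices of linear forms.

In [B+] the field is fixed. We fix $G$ instead and let $F$ vary. Suppose the Hessian of $F$ has content about $T^2/S$, so that $r(K)\gg T^2S$. There are two regimes.

- For small $S$, the forms $F$ lie in about $S^3$ pencils. On each pencil the equation is a conic, and we count its points uniformly, following Heath-Brown [H]. This gives roughly $T^2S^3+T^{8/3}S$.
- For large $S$, we take two classes of the same field. Their quadratic forms nearly determine $F$, because any competitor produces a short vector in the lattice attached to the product of the two classes. This gives roughly $T^3S^{1/2}$.

The two bounds meet at $S=T^{2/5}$, where both are $(T^2S)^{4/3}$.

### 1.4. The organization of the paper

Section 2 collects facts on binary forms and conics. In Part 1 we state three estimates (§3) and deduce the theorems above from them (§4). Part 2 contains their proofs.

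## 2. Preliminaries

### 2.1. Conventions

Throughout, $T\ge2$ and $1\le t\ll T^{1/3}$ are parameters. Implied constants depend at most on $\varepsilon$, whose value may change from line to line. A quantity is *moderate* if it is at most $T^{O(1)}$. We write $\mathrm N$ for the ideal norm.

If $N$ is a moderate nonzero integer, then $2^{\omega(N)}\le\tau(N)\ll T^\varepsilon$. By Rankin's trick, the maximal order of an étale $\mathbb Q$-algebra of degree at most $3$ has $O(T^\varepsilon)$ ideals of moderate norm supported above $N$.

Suppose a symmetric convex body has successive minima $\lambda_1\le\lambda_2\le\lambda_3$ with respect to a lattice of rank $3$. Then the number of nonzero lattice points in it is
$$\ll \lambda_1^{-1}+(\lambda_1\lambda_2)^{-1}+(\lambda_1\lambda_2\lambda_3)^{-1}.\tag{2.1}$$
Areas in a lattice of rank $2$ are normalized so that the covolume is $1$. A symmetric convex region of area $A$ contains $O(1+A)$ primitive vectors.

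### 2.2. Binary forms and cubic fields

Let $V_n$ be the lattice of integral binary forms of degree $n$. For a real form put
$$\Big\|\sum a_ix^{n-i}y^i\Big\|=\max_i|a_i|\,t^{n-2i}.$$
This is the usual height after the substitution $(x,y)\mapsto(tx,y/t)$, which has determinant $1$. Hence $\|FG\|\asymp\|F\|\|G\|$. For $F\in V_3$ and $G\in V_2$ we also have
$$|\mathrm{disc}\,G|\ll\|G\|^2,\qquad|\mathrm{Res}(F,G)|\ll\|F\|^2\|G\|^3 .$$
In particular $\|G\|\gg1$ when $\mathrm{disc}\,G\ne0$. We write $Y_F\subset\mathbb P^1_{\mathbb Z}$ for the zero scheme of a form $F$.

Let $G\in V_2$ have nonzero discriminant, and write $G=mP$ with $m\ge1$ and $P$ primitive. Then $Y_P$ is the spectrum of the order $R_P$ of discriminant $\mathrm{disc}\,P$ in a quadratic étale algebra $k_P$. Let $d_G=d_P$ be the discriminant of $k_P$. It equals $1$ exactly when $G$ is reducible over $\mathbb Q$.

**Lemma 2.1.** *Let $U\ge1$ be moderate. Consider the sum of $|d_G|^{-1/2}$ over $G\in V_2$ with $\mathrm{disc}\,G\neq0$ and $\|G\|\le U$. The forms not divisible by $y$ contribute $O(T^\varepsilon U^2)$, and the others contribute $O(t^2U^2)$. In particular, $O(T^\varepsilon t^2U^2)$ of these forms are reducible.*

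*Proof.* Write $G=g_0x^2+g_1xy+g_2y^2$. There are $O(t^2U^2)$ forms with $g_0=0$ and $O(U^2)$ with $g_2=0$. If $g_0g_2\ne0$, then $g_1$ and $\mathrm{disc}\,G$ determine $G$ in $O(T^\varepsilon)$ ways. There are $O(U)$ values of $g_1$, and $O(U|d|^{-1/2})$ values of $\mathrm{disc}\,G$ with $d_G=d$. Now sum over $|d|\ll U^2$. ∎

Let $K$ be a cubic field. Its index forms $F=\sum a_ix^{3-i}y^i$ make up one $\mathrm{GL}_2(\mathbb Z)$-class of primitive irreducible forms of discriminant $\Delta_K$. Let $\theta\in K$ be a root of $F(x,1)$, and let $\mathfrak b$ be the fractional ideal $(\theta,1)$. We use the following standard facts (see [W2]):

- the point $(\theta:1)$ identifies $\mathrm{Spec}\,\mathcal O_K$ with $Y_F$;
- $\mathrm N\mathfrak b=|a_0|^{-1}$;
- $G\mapsto G(\theta,1)$ is a bijection $V_2\to\mathfrak b^2$.

So for $G\ne0$ the ideal $\mathfrak n_F(G)=G(\theta,1)\mathfrak b^{-2}$ defines $Y_F\cap Y_G$ in $Y_F$, and it has norm $|\mathrm{Res}(F,G)|$.

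**Definition 2.2.** An index form $F$ of a cubic field $K$ is *admissible* for $(T,t)$ if $\|F\|\le CT$ and $|\Delta_K|\ge T^4$. Here $C$ is a large absolute constant.

Admissible forms satisfy $\|F\|\asymp T$, and there are $O(T^4)$ of them.

**Lemma 2.3.** *Suppose $T^4\le|\Delta_K|<16T^4$. Then there is a power of two $t$, with $1\le t\ll T^{1/3}$, for which $K$ has at least $t^2$ admissible forms.*

*Proof.* Real binary cubic forms of nonzero discriminant fall into two $\mathrm{GL}_2(\mathbb R)$-orbits. So for an index form $F$ there is a real matrix $g$ of determinant $\pm1$ such that $F\circ g$ has coefficients $O(T)$. Changing $F$ in its class, we may take $g$ in a Siegel set. Then $\|F\|\ll T$ for some power of two $t\ge1$, and $a_0\neq0$ gives $t^3\ll T$. The forms $F(x+jy,y)$ with $0\le j<t^2$ are distinct and have norm $O(T)$. ∎

### 2.3. Conics

We use the following result of Browning and Heath-Brown [BH, Corollary 2].

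**Theorem 2.4.** *Let $\Psi$ be a nonsingular integral ternary quadratic form. Let $\Delta$ be the determinant of its Hessian matrix, and $D$ the gcd of the $2\times2$ minors of that matrix. The number of primitive zeros of $\Psi$ in a box $|x_i|\le B_i$ of volume $\mathcal V$ is*
$$\ll\tau(\Delta)\big(1+\mathcal V^{1/3}D^{1/2}|\Delta|^{-1/3}\big).$$

The same holds for any symmetric convex body of volume $\mathcal V$. Indeed, if its lattice points lie in a plane, it contains at most four primitive zeros. Otherwise it lies in a box of volume $O(\mathcal V)$ with respect to a reduced basis.

**Lemma 2.5.** *Let $R$ be a nondegenerate integral quadratic form of content $\gamma$ on a lattice of rank $2$. Let $\mathcal E$ be a symmetric convex body of area $A$, and put $\mu=\max_{\mathcal E}|R|$. Suppose $\mu$ and $1/A$ are moderate. Then the number of primitive $v\in\mathcal E$ for which $|R(v)|$ is a square is*
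$$\ll T^\varepsilon\big(1+A\sqrt{\gamma/\mu}\big).$$

*Proof.* We may replace $\mathcal E$ by a comparable ellipse. Choose real coordinates $x,y$ in which $\mathcal E$ is the unit disc and $\pm R=\mu(x^2+\eta y^2)$ with $0<|\eta|\le1$. Then $|\mathrm{disc}\,R|\asymp\mu^2|\eta|/A^2$, so $\mathrm{disc}\,R$ and $1/\eta$ are moderate.

Let $k=|R(v)|^{1/2}$. If $|x|\le2|\eta|^{1/2}$, then $k\ll(\mu|\eta|)^{1/2}$. If $\rho<|x|\le2\rho$ with $\rho\ge2|\eta|^{1/2}$, then
$$k=\mu^{1/2}|x|+O(\mu^{1/2}|\eta|/\rho).$$
Hence $(v,k)$ lies in one of $O(\log T)$ symmetric convex bodies of volume $O(A\mu^{1/2}|\eta|)$. Apply Theorem 2.4 to $k^2\pm R(v)$, for which $|\Delta|\asymp|\mathrm{disc}\,R|$ and $D\asymp\gamma$. ∎

# Part 1. Selmer classes and three estimates

## 3. Selmer classes and quadratic forms

Let $F$ be admissible, with field $K$. The finite group
$$\mathrm{Sel}(K)=\{\delta\in K^\times:(\delta)\text{ is the square of a fractional ideal}\}\big/\pm K^{\times2}$$
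surjects onto $\mathrm{Cl}(K)[2]$. Taking norms shows that a rational number can only represent the trivial class.

Let $\theta_1,\theta_2,\theta_3$ be the conjugates of $\theta$, and put $\rho_j=\max(t,|\theta_j|/t)$. Given $\delta$ with $(\delta)=\mathfrak c^2$, define
$$\Lambda_\delta=\mathfrak b\mathfrak c^{-1}=\{\beta\in K:\delta\beta^2\in\mathfrak b^2\},\qquad \nu_\delta(\beta)=\max_j|\delta_j|^{1/2}|\beta_j|/\rho_j .$$

**Lemma 3.1.** *The covolume of $\Lambda_\delta$, divided by the volume of the unit ball of $\nu_\delta$, is $\asymp T$. If $G(\theta,1)=\delta\beta^2$, then $\|G\|\asymp\nu_\delta(\beta)^2$.*

*Proof.* Factoring $F(tx,y/t)$ gives $|a_0|\rho_1\rho_2\rho_3\asymp T$. The ratio in question is therefore
$$\asymp\frac{|\Delta_K|^{1/2}\,\mathrm N\mathfrak b}{\mathrm N\mathfrak c}\cdot\frac{\mathrm N\mathfrak c}{\rho_1\rho_2\rho_3}\asymp T .$$
Since $|\Delta_K|\asymp\|F\|^4$, the three roots $(\theta_j/t:t)$ of $F(tx,y/t)$ are at chordal distance $\gg1$ from each other. Interpolation at these points gives $\|G\|\asymp\max_j|G(\theta_j,1)|/\rho_j^2$. ∎

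A *marked form* is a pair $(F,c)$ with $F$ admissible and $1\ne c\in\mathrm{Sel}(K)$. For each marked form, fix $G_{F,c}\in V_2$ of least norm such that $G_{F,c}(\theta,1)$ represents $c$. Lemma 3.1 and Minkowski's theorem give
$$\|G_{F,c}\|\ll T^{2/3}.\tag{3.1}$$
There are $O(T^2)$ forms satisfying (3.1), because $t^2\ll T^{2/3}$. The remark on rational numbers shows that $\mathrm{disc}\,G_{F,c}\ne0$. It also shows that, for fixed $F$, distinct classes give non-proportional forms.

Write $G_{F,c}=mP$. Let $\mathfrak n_P(F)$ be the ideal cut out by $F$ in the maximal order of $k_P$. It has norm $|\mathrm{Res}(F,P)|$.

**Lemma 3.2.** *The integer $|\mathrm{Res}(F,G_{F,c})|$ is a nonzero square. The ideal $\mathfrak n_P(F)$ has even valuation at each prime not dividing $\mathrm{disc}\,G_{F,c}$.*

*Proof.* Put $G=G_{F,c}$. The ideal $\mathfrak n_F(G)$ is a square, which gives the first claim. It also shows that each local ring of $Y_F\cap Y_G$ has even length. Away from $\mathrm{disc}\,G$, the scheme $Y_G=Y_P$ is étale over $\mathbb Z$, so there these lengths are the valuations of $\mathfrak n_P(F)$. ∎

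We can now state the three estimates. A *pencil* is a primitive sublattice $\Pi\subset V_3$ of rank $2$. Let $A(\Pi)$ be the area of $\{F\in\Pi_{\mathbb R}:\|F\|\le CT\}$.

**Theorem 3.3.** *Let $\Pi$ be a pencil and $\mathcal G\subset V_2$ a finite set. The number of marked forms with $F\in\Pi$ and $G_{F,c}\in\mathcal G$ is*
$$\ll T^\varepsilon\big(\#\mathcal G+T^{2/3}A(\Pi)\big).$$

**Theorem 3.4.** *Let $s(F)$ be the number of $c\ne1$ for which $G_{F,c}$ is irreducible over $\mathbb Q$. Then*
$$\sum_{F\text{ admissible}}s(F)\big(s(F)-1\big)\ll t^2T^{4+\varepsilon}.$$

**Theorem 3.5.** *The number of marked forms with $G_{F,c}$ reducible over $\mathbb Q$ is $O(t^2T^{11/3+\varepsilon})$.*

## 4. Reduction to Theorems 3.3–3.5

### 4.1. Theorems 3.3–3.5 ⟹ Theorem 1.6

Write the Hessian of an index form as
$$(a_1^2-3a_0a_2)x^2+(a_1a_2-9a_0a_3)xy+(a_2^2-3a_1a_3)y^2=eQ,$$
with $e\ge1$ and $Q=q_0x^2+q_1xy+q_2y^2$ primitive. Then $e$ depends only on $K$, and $e^2\,\mathrm{disc}\,Q=-3\Delta_K$.

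A prime $p\ge5$ divides $\Delta_K$ at most twice. If it does so twice, then $F$ is a constant times a cube modulo $p$, so $p\mid e$. The powers of $2$ and $3$ in $\Delta_K$ are bounded. Hence
$$|\Delta_K|\ll e\,r(K).\tag{4.1}$$

Choose powers of two $T\ge2$ and $S\ge1$ with $T^4\le|\Delta_K|<16T^4$ and
$$4T^2/S<e\le8T^2/S.\tag{4.2}$$
If $r(K)\le X$, then $T^2S\ll X$ by (4.1). Let $\mathcal F$ be the set of forms admissible for $(T,t)$ that satisfy (4.2), and put $Z=(T^2S)^{4/3}$. There are $O(\log^3 2X)$ triples $(T,S,t)$ to consider. By Lemma 2.3 it is enough to prove, for large $T$, that
$$\#\mathcal F+\#\{\text{marked forms }(F,c):F\in\mathcal F\}\ll t^2T^\varepsilon Z.\tag{4.3}$$

**Lemma 4.1.** *The set $\mathcal F$ is covered by $O(t^2S^3)$ pencils with $A(\Pi)\ll T^2/S^2$. If $S$ exceeds an absolute constant, then $O(S^3)$ such pencils suffice.*

*Proof.* Direct expansion shows that $F$ lies in the pencil $\Pi_Q$ defined by
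$$3q_2a_0-q_1a_1+q_0a_2=0,\qquad q_2a_1-q_1a_2+3q_0a_3=0 .$$
Up to sign and a common factor dividing $3$, the Plücker coordinates $p_{01},p_{23},p_{03}$ of $\Pi_Q$ are
$$3q_0^2,\qquad3q_2^2,\qquad q_1^2-q_0q_2 .$$
Projection to the coordinates $(a_i,a_j)$ gives $|p_{ij}|A(\Pi_Q)\ll T^2t^{2i+2j-6}$. Hence $A(\Pi_Q)\ll T^2/\|Q\|^2$.

By (4.2) we have $\|Q\|\ll S$ and $|\mathrm{disc}\,Q|\gg S^2$, so $\|Q\|\asymp S$. There are $O(S^3)$ such $Q$ with $q_0\ne0$, and $O(t^2S^2)$ with $q_0=0$. In the latter case $-3\Delta_K$ is a square, so every ramified prime $p\ge5$ divides $e$. Then $e\gg T^2$ and $S\ll1$. ∎

It follows that
$$\#\mathcal F\ll t^2T^2S\quad(S\le T),\qquad\#\mathcal F\ll T^4\quad(S>T).\tag{4.4}$$
Both bounds are $O(t^2Z)$, so it remains to count marked forms.

Suppose $S\le T^{2/5}$. Apply Theorem 3.3 to each pencil, with $\mathcal G$ the set of all forms satisfying (3.1). The total is
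$$\ll t^2T^\varepsilon\big(T^2S^3+T^{8/3}S\big)\ll t^2T^\varepsilon Z .$$

Suppose now $S>T^{2/5}$. Since $s\le1+\sqrt{s(s-1)}$ for integers $s\ge 0$, Theorem 3.4 and Cauchy–Schwarz give
$$\sum_{F\in\mathcal F}s(F)\ll\#\mathcal F+tT^{2+\varepsilon}(\#\mathcal F)^{1/2}.$$
By (4.4), the last term is $O(t^2T^{3+\varepsilon}S^{1/2})$ if $S\le T$, and $O(tT^{4+\varepsilon})$ if $S>T$. Both are $O(t^2T^\varepsilon Z)$.

The marked forms with $G_{F,c}$ reducible are left. If $S\ge T^{3/4}$, then $T^{11/3}\le Z$ and Theorem 3.5 applies. If $T^{2/5}<S<T^{3/4}$, let $\mathcal G$ be the set of reducible forms of nonzero discriminant satisfying (3.1). Lemmas 2.1 and 4.1 and Theorem 3.3 give
$$\ll T^\varepsilon S^3\big(t^2T^{4/3}+T^{8/3}S^{-2}\big)\ll t^2T^\varepsilon Z .$$
This proves (4.3). ∎

### 4.2. Theorem 1.6 ⟹ Theorem 1.4

A field $K$ of degree at most $3$ has $O(8^{\omega(r)}h_2(K))$ quadratic extensions unramified at all finite primes not dividing $r$. Together with genus theory, this shows that $O(r^\varepsilon)$ quartic fields with a quadratic subfield have $r(L)=r$.

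Any other quartic field $L$ has Galois group $A_4$ or $S_4$. Its normal closure is then the normal closure of a quadratic extension of a cubic field $K$, and this extension determines $L$. As $r(K)$ divides $r(L)$,
$$N_4(X)\ll X^{1+\varepsilon}+X^\varepsilon\sum_{r(K)\le X}h_2(K)\frac X{r(K)}.$$
Theorem 1.6 and partial summation finish the proof. ∎

### 4.3. Theorem 1.4 ⟹ Theorem 1.5

Each quartic field $L$ with group $A_4$ or $S_4$ accounts for $O(1)$ projective representations. Fix one, and put $r=r(L)$. Its lifts are the twists $\rho\otimes\chi$ of any one lift by Dirichlet characters.

The conductor exponent of $\rho\otimes\chi$ at $p$ depends only on the component $\chi_p$ on $\mathbb Z_p^\times$. Let $n_p(a)$ be the number of $\chi_p$ giving exponent $a$. Considering inertia invariants, we find $n_p(0)\le1$ and $n_p(1)\le2$. Moreover $n_p(0)=0$ if $p\mid r$, and $n_p(1)=0$ if $p\nmid r$.

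The upper ramification groups $I_p^u$ act by scalars for $u>u_p$, where $u_p=0$ for $p\ge5$ and $u_2,u_3$ are absolute constants. So a lift with exponent $a\ge2$ is trivial on $I_p^u$ for $u>\max(u_p,a/2-1)$. The ratio of two characters counted by $n_p(a)$ is trivial on the same groups. Hence $n_p(a)\ll p^{a/2}$, and
$$\sum_\chi\mathrm{cond}(\rho\otimes\chi)^{-1-\varepsilon}\le\prod_{p\mid r}O(p^{-1})\prod_{p\nmid r}\big(1+O(p^{-1-2\varepsilon})\big)\ll r^{-1+\varepsilon}.$$
Thus $O(X^{1+\varepsilon}/r)$ lifts have conductor at most $X$, and none do if $r>X$. Summing over $L$ with Theorem 1.4 gives the result. ∎

# Part 2. Proof of the three estimates

## 5. The proof of Theorem 3.3

If the admissible forms in $\Pi$ are all proportional, the count is at most $2\#\mathcal G$. So assume that two of them are independent. Then $A=A(\Pi)\gg1$, and $\Pi$ contains $O(A)$ admissible forms. Choose a basis $F_1,F_2$ of $\Pi$ with moderate coefficients. Since $\Pi$ contains an irreducible cubic, $N=\mathrm{Res}(F_1,F_2)$ is nonzero.

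Let $P$ run over primitive quadratic forms with $\mathrm{disc}\,P\ne0$ and $\|P\|\ll T^{2/3}$. The quadratic form $\mathrm{Res}(\,\cdot\,,P)$ on $\Pi$ is the product of the evaluations at the two roots of $P$. It is therefore degenerate exactly when $P$ divides a nonzero member of $\Pi_{\mathbb C}$. This is the condition that $P$ be a zero of the ternary quadratic form
$$\Psi(P)=\det(F_1,F_2,xP,yP).$$

### 5.1. The degenerate case

**Lemma 5.1.** *The form $\Psi$ is nonsingular.*

*Proof.* Otherwise its complex zero locus contains a projective line of quadratic forms. Each of these defines a divisor contained in a fibre of the degree $3$ map $F_1/F_2$.

If the forms on the line have a common root, they all divide one cubic, which is impossible. If they have none, they define a map of degree $2$ through which $F_1/F_2$ factors. This is impossible because $3$ is odd. ∎

After dividing $\Psi$ by its content, we have $D^2\ll|\Delta|$ in the notation of Theorem 2.4. The region $\|P\|\ll T^{2/3}$ has volume $O(T^2)$, so $\Psi$ has $O(T^{2/3+\varepsilon})$ zeros $P$. A pair $(F,P)$ determines at most one class $c$. The degenerate case thus contributes $O(T^{2/3+\varepsilon}A)$.

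### 5.2. The nondegenerate case

Let $\gamma_P$ be the content of $\mathrm{Res}(\,\cdot\,,P)$ on $\Pi$. Let $\mu_P$ be the maximum of its absolute value on $\{F\in\Pi_{\mathbb R}:\|F\|\le CT\}$. By Lemmas 3.2 and 2.5, a form $mP\in\mathcal G$ contributes
$$\ll T^\varepsilon\big(1+A\sqrt{\gamma_P/\mu_P}\big).$$
For each $P$ there are $O(T^{2/3})$ values of $m$, by (3.1). So it suffices to prove
$$\sum_P\sqrt{\gamma_P/\mu_P}\ll T^\varepsilon.\tag{5.1}$$

Fix one admissible $F\in\Pi$, with its $K$, $\theta$ and $\mathfrak b$.

**Lemma 5.2.** *Let $\mathfrak a$ be a fractional ideal of $K$. Suppose $B_1B_2B_3=V\,\mathrm N\mathfrak a$ with $1\le V\ll T^4$, the $B_j$ being equal at conjugate complex embeddings. Then $O(V^{1/2})$ elements $\alpha\in\mathfrak a$ satisfy $|\alpha_j|\le B_j$ for all $j$.*

*Proof.* Let $\lambda_i$ be the successive minima of this box. Nonzero elements of $\mathfrak a$ have absolute norm at least $\mathrm N\mathfrak a$, so $\lambda_1\ge V^{-1/3}$.

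The trace dual of $\mathfrak a$ is an ideal of norm $(|\Delta_K|\mathrm N\mathfrak a)^{-1}$. The same reasoning shows that its first minimum for the dual box is $\gg(V/T^4)^{1/3}$. By transference, $\lambda_3\ll(T^4/V)^{1/3}$.

Finally $\lambda_1\lambda_2\lambda_3\asymp T^2/V$. By (2.1), the count is
$$\ll V^{1/3}+V^{2/3}T^{-2/3}+VT^{-2}\ll V^{1/2}.\qquad∎$$

Suppose $p\mid\gamma_P$. Over $\overline{\mathbb F}_p$, evaluation at one root of $P$ then vanishes on all of $\Pi$, so $p\mid N$. Let $\mathfrak e$ be the part of $\mathfrak n_F(P)$ supported above $N$. Since $\gamma_P$ divides $|\mathrm{Res}(F,P)|=\mathrm N\mathfrak n_F(P)$, we get $\gamma_P\le\mathrm N\mathfrak e$. Also $\mu_P\ge\mathrm N\mathfrak n_F(P)$. Hence
$$\mu_P/\gamma_P\ \ge\ V_P:=\mathrm N\mathfrak n_F(P)/\mathrm N\mathfrak e,\qquad1\le V_P\ll T^4 .$$

The conjugates of $P(\theta,1)$ and their inverses are moderate. Sort the $P$ by the ideal $\mathfrak e$ and by the dyadic sizes of these conjugates. This gives $O(T^\varepsilon)$ groups.

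Within a group, $P(\theta,1)$ lies in $\mathfrak a=\mathfrak b^2\mathfrak e$, and $V_P\asymp V$ for a fixed $V$. By Lemma 5.2 the group has $O(V^{1/2})$ members, each contributing $O(V^{-1/2})$ to (5.1). This proves Theorem 3.3. ∎

## 6. The proof of Theorem 3.4

### 6.1. Square roots along a quartic

For $i=1,2$, let $G_i=m_iP_i$ be forms of nonzero discriminant satisfying (3.1), with no common root. Let $\mathcal A$ be the set of admissible $F$ for which both $G_1$ and $G_2$ occur among the $G_{F,c}$. Put $w(P)=\|P\|\,|d_P|^{-1/2}$.

**Proposition 6.1.** *The set $\mathcal A$ can be divided into $O(T^\varepsilon w(P_1)w(P_2))$ cells with the following property. For any $F,F'$ in one cell there is $M\in V_3$ with*
$$\|M\|\ll T,\qquad P_1P_2\ \big|\ M^2-FF' .$$

*Proof.* Write $Y_i,R_i,k_i$ for $Y_{P_i},R_{P_i},k_{P_i}$. We refine a partition in four steps.

*Step 1: rational square roots.* For $F,F'\in\mathcal A$, the ratio $F'/F$ defines an element of $k_i^\times$. By Lemma 3.2 its valuations are even away from $\mathrm{disc}\,G_i$. By genus theory, such elements fill $O(T^\varepsilon)$ classes modulo squares.

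So we may form $O(T^\varepsilon)$ cells, each with a base point $F_*$, on which $F/F_*=\xi_i(F)^2$ in $k_i$. Fix these square roots. For $F,F'$ in a cell put
$$\phi_i=\xi_i(F')/\xi_i(F).$$
Since $P_1P_2$ has four distinct roots, there is a unique rational cubic form $M$ equal to $\phi_iF$ on the generic fibre of $Y_i$ for $i=1,2$. The form $M^2-FF'$ vanishes at all four roots.

We must make $M$ integral and small. Put $Y=Y_{P_1P_2}$. As $\mathcal O(-1)$ has no cohomology on $\mathbb P^1_{\mathbb Z}$, restriction identifies $V_3$ with $H^0(Y,\mathcal O(3))$. Integrality can therefore be checked locally on $Y$. Away from $N=\mathrm{disc}(P_1P_2)$ the scheme $Y$ is normal, and $M^2=FF'$ shows that $M$ is integral there.

*Step 2: units at the primes dividing $N$.* Subdivide by the image of $\xi_i(F)$ in
$$\prod_{p\mid N}(k_i\otimes\mathbb Q_p)^\times/(R_i\otimes\mathbb Z_p)^\times .$$
The valuations of $\xi_i(F)$ above $N$ are determined by the part of $\mathfrak n_{P_i}(F)$ above $N$. They take $O(T^\varepsilon)$ values.

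Let $\iota_i=(\mathrm{disc}\,P_i/d_{P_i})^{1/2}$ be the conductor of $R_i$. For given valuations, the number of images is at most $\iota_i\prod_{p\mid\iota_i}(1+1/p)$. So this step multiplies the number of cells by $O(T^\varepsilon\iota_1\iota_2)$. Afterwards $\phi_i\in(R_i\otimes\mathbb Z_p)^\times$ for all $p\mid N$.

*Step 3: gluing.* Let $B$ be the ring of $Y_1\cap Y_2$. It is finite and supported above $N$. Let $J\subset B$ be the annihilator of the restriction of $F$. The forms in a cell differ by units of $B$, so $J$ depends only on the cell.

On $Y_1\cap Y_2$ we have $\phi_1^2F=F'=\phi_2^2F$. Hence
$$\psi(F,F')=\phi_1/\phi_2\in(B/J)^\times$$
has square $1$. It satisfies $\psi(F,F')\psi(F',F'')=\psi(F,F'')$.

The group $(B/J)^\times$ is a quotient of $\prod_{p\mid N}(R_1\otimes\mathbb Z_p)^\times$, and each factor is topologically generated by $O(1)$ elements. So $\psi$ takes $O(T^\varepsilon)$ values, and we subdivide to make $\psi=1$ on each cell.

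The sections $\phi_1F$ and $\phi_2F$ now agree on $Y_1\cap Y_2$. Since $P_1$ and $P_2$ are coprime, $Y$ is the scheme-theoretic union of $Y_1$ and $Y_2$. The two sections therefore glue over $\mathbb Z_p$ for each $p\mid N$, and $M\in V_3$.

*Step 4: the real place.* Apply the substitution $(tx,y/t)$, followed by a rotation that puts the four roots in a bounded part of the affine line. Then dehomogenize. The roots $\sigma_i,\sigma_i'$ of $P_i$ are at distance
$$\eta_i\asymp|\mathrm{disc}\,P_i|^{1/2}/\|P_i\|\ll1 .$$
We have $|F(\sigma_i)|,|F(\sigma_i')|\ll T$ and $|\mathrm{Res}(F,P_i)|\ge1$. So the values of $\xi_i(F)$ at these roots, and their inverses, are moderate. The ratio of the two values is real if the roots are real, and has modulus $1$ otherwise.

Let $\kappa>0$ be a small absolute constant. Subdivide by the value at $\sigma_i$, to relative precision $\kappa$, and by the ratio, to relative precision $\kappa\eta_i$. This multiplies the number of cells by $O((\eta_1\eta_2)^{-1}\log^4T)$. Within a cell,
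$$\phi_i(\sigma_i)=1+O(\kappa),\qquad\phi_i(\sigma_i)-\phi_i(\sigma_i')=O(\kappa\eta_i).$$
So $\phi_i$ is interpolated by a real linear polynomial $u_i$ such that $u_i-1$ has coefficients $O(\kappa)$.

In the basis $1,x,x^2,x^3$, the algebra $\mathbb R[x]/(P_1P_2)$ has bounded structure constants. For small $\kappa$, the element $u_1+u_2$ therefore has a bounded inverse. Evaluating at the four roots gives the identity
$$M=\frac{F'+u_1u_2F}{u_1+u_2}$$
in this algebra. Hence $\|M\|\ll T$.

As $\iota_i/\eta_i\asymp w(P_i)$, the number of cells is as claimed. ∎

### 6.2. The size of a cell

Call $F\in\mathcal A$ *ordered* if, writing $G_i=G_{F,c_i}$, we have
$$\|G_{F,c_1c_2}\|\ge\max(\|G_1\|,\|G_2\|).$$

**Lemma 6.2.** *A cell that contains an ordered form has*
$$\ll T^2(m_1m_2)^{1/2}(\|P_1\|\|P_2\|)^{-3/2}$$
*elements.*

*Proof.* Fix an ordered $F$ in the cell and work in its field $K$. Put
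$$m=m_1m_2,\qquad U=\|P_1\|\|P_2\|,\qquad\delta=G_1(\theta,1)G_2(\theta,1).$$
Then $\delta$ represents $c_1c_2$.

For $F'$ in the cell, take $M$ from Proposition 6.1. By Gauss's lemma, $M^2-FF'=P_1P_2E$ with $E\in V_2$, and $\|E\|\ll T^2/U$. The element $\beta=mM(\theta,1)/\delta$ satisfies
$$\delta\beta^2=mE(\theta,1)\in m\mathfrak b^2 .$$
So $\nu_\delta(\beta)^2\ll mT^2/U$ by Lemma 3.1. Also $\beta\in\mathfrak m\Lambda_\delta$, where $\mathfrak m$ is the largest ideal with $\mathfrak m^2\subset(m)$.

Since $\mathrm N\mathfrak m\ge m^{3/2}$, the product of the successive minima of $\mathfrak m\Lambda_\delta$ for $\nu_\delta$ is $\gg m^{3/2}T$. The square of its first minimum is $\gg\|G_{F,c_1c_2}\|$, by the minimality of that form. This is at least $(mU)^{1/2}$, because $F$ is ordered. By (2.1), the number of possible $\beta$ is
$$\ll1+\frac{mT^2/U}{(mU)^{1/2}}+\frac{(mT^2/U)^{3/2}}{m^{3/2}T}\ll\frac{m^{1/2}T^2}{U^{3/2}},$$
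where the last step uses $U\ll T^{4/3}$.

Finally, $\beta$ determines $M$ modulo $\mathbb ZF$. As $\|M\|\ll T\ll\|F\|$, this leaves $O(1)$ choices for $M$. In turn $M$ determines the values of $F'$ at four distinct points, and hence $F'$. ∎

### 6.3. Summation

Let $c\ne c'$ be two classes counted by $s(F)$. The forms attached to $c$, $c'$ and $cc'$ are pairwise non-proportional, and at most one is reducible. So no two of them have a common root.

Let $G_1,G_2$ be two of least norm among the three. Then $F$ is ordered for this pair, and $(F,G_1,G_2)$ determines $(c,c')$ in at most six ways. By Proposition 6.1 and Lemma 6.2,
$$\sum_Fs(F)(s(F)-1)\ll T^{2+\varepsilon}\sum_{G_1,G_2}\ \prod_{i=1}^2\frac{m_i^{1/2}w(P_i)}{\|P_i\|^{3/2}} .$$
Summing over $m_i\ll T^{2/3}/\|P_i\|$ bounds the right side by
$$T^{4+\varepsilon}\sum_{P_1,P_2}\ \prod_{i=1}^2\|P_i\|^{-2}|d_{P_i}|^{-1/2}.$$
Here $P_1$ and $P_2$ have no common root, so at most one is divisible by $y$. Lemma 2.1, applied in dyadic ranges, shows that the last sum is $O(t^2T^\varepsilon)$. This proves Theorem 3.4. ∎

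## 7. The proof of Theorem 3.5

**Lemma 7.1.** *A form $G=mP$ equals $G_{F,c}$ for $O(T^{3+\varepsilon}\|P\|^{-3/2})$ marked forms.*

*Proof.* We may assume that $\mathrm{disc}\,G\ne0$ and that (3.1) holds. Put $U=\|P\|$.

The quotient $L=V_3/PV_1$ is free of rank $2$, and $R=\mathrm{Res}(\,\cdot\,,P)$ is a nondegenerate quadratic form on it. It is primitive, because over each $\overline{\mathbb F}_p$ some cubic is coprime to $P$.

The body $\|F\|\le CT$ has volume $\asymp T^4$, and its section by $PV_1\otimes\mathbb R$ has area $\asymp(T/U)^2$. So its image $\mathcal E$ in $L_{\mathbb R}$ has area $\asymp T^2U^2$. Moreover $\max_{\mathcal E}|R|\asymp T^2U^3$. Since $T/U\gg t$, each point of $L$ lifts to $O(T^2/U^2)$ admissible forms.

Write the image of $F$ in $L$ as $jv$, with $j\ge1$ and $v$ primitive. Then $j^2\le|R(F)|\ll T^4$. By Lemma 3.2, the integer $m|R(v)|$ is a nonzero square, and $j$ has even valuation at every prime not dividing $R(v)\,\mathrm{disc}\,G$.

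Restrict to $J\le j<2J$. Lemma 2.5, applied to $mR$ and $J^{-1}\mathcal E$, leaves $O(T^\varepsilon(1+TU^{1/2}/J))$ choices for $v$. Each allows $O(T^\varepsilon J^{1/2})$ values of $j$. Summing over dyadic $J\ll T^2$ gives $O(T^{1+\varepsilon}U^{1/2})$ images. Multiplying by $T^2/U^2$ proves the lemma. ∎

By Lemma 2.1, there are $O(T^\varepsilon t^2U^2)$ reducible $P$ with nonzero discriminant and $\|P\|\asymp U$. Each has $O(T^{2/3}/U)$ multiples satisfying (3.1). Hence the number of marked forms in Theorem 3.5 is
$$\ll T^\varepsilon\sum_{U\gg1\ \text{dyadic}}t^2U^2\cdot\frac{T^{2/3}}U\cdot\frac{T^3}{U^{3/2}}\ll t^2T^{11/3+\varepsilon}.\qquad∎$$
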